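\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.6cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{pro}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[theorem]{Remark}
\numberwithin{equation}{section}
\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\H{\mathcal H}
\def\L{\mathcal L}
\def\T{\mathsf T}
\def\eps{\varepsilon}
\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\ps}[2]{\langle #1,#2\rangle}

\begin{document}
\title[Almost every measurable conductivity]{Spectral inequalities, control and unique continuation for almost every bounded measurable conductivity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $A_0$ be any bounded measurable, symmetric, uniformly elliptic matrix on a Lipschitz domain of $\R^n$, $n\ge3$. We multiply it by $e^b$, where $b$ is an arbitrarily small smooth random function whose law does not depend on $A_0$. We prove that, almost surely, the operator $-\dive(e^bA_0\nabla)$ satisfies a Lebeau--Robbiano spectral inequality with a sublinear exponent. Hence its heat equation is null controllable from every open set in every time. Its eigenfunctions obey the tunneling estimate of the smooth theory up to logarithms, and weak unique continuation holds. Each of these properties can fail for $b=0$.
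\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Carleman estimates and their consequences}
Consider $L=-\dive(A(x)\nabla)$ on a bounded domain, with Dirichlet conditions. For smooth data, Carleman estimates give three basic results. First, a solution of $Lu=0$ that vanishes on an open set vanishes identically. Second, a sum of eigenfunctions with eigenvalues at most $\lambda$ satisfies $\norm u_{L^2}\le e^{C\sqrt\lambda}\norm u_{L^2(\omega)}$ for every open set $\omega$, and the heat equation is null controllable \cite{LR,JL,FI}. Third, the corresponding bound for eigenfunctions and quasimodes \cite{DF} forces damped waves to decay logarithmically \cite{Le,Bu}.

Lipschitz coefficients are enough for this theory, see \cite{BM}. In dimension $n\ge3$, H\"older coefficients are not. Unique continuation fails in the examples of A.~Pli\'s \cite{Pl} and K.~Miller \cite{Mi}, and N.~Filonov \cite{Fi} constructed a compactly supported eigenfunction.

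\subsection{Discontinuous coefficients}
Real media are seldom continuous, and much work has been devoted to jumps. In one dimension, null controllability holds for bounded measurable coefficients \cite{AE}. In higher dimensions, jumps across a smooth interface were treated by A.~Doubova, A.~Osses and J.-P.~Puel \cite{DOP} under a monotonicity condition, by J.~Le~Rousseau and L.~Robbiano \cite{LRR10,LRR11} without it, and by J.~Le~Rousseau and N.~Lerner \cite{LL} for general anisotropic matrices. The smoothness on each side was lowered to Lipschitz in \cite{DFLVW}. For scalar conductivities, M.~Liu \cite{Liu} recently obtained unique continuation at regularity $C^{1/2}$.

All the multidimensional results just quoted assume some regularity of the coefficient or of its jump set. The authors of \cite{LL} ask what remains for a matrix in $BV\cap L^\infty$. In another direction, S.~Krymskii, A.~Logunov and F.~Pagano \cite{KLP} ask for a method that would use randomness of the coefficients in unique continuation. Existing work on random divergence-form operators, such as \cite{DV}, takes deterministic unique continuation as an input.

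We show here that the three results above survive for \emph{almost every} bounded measurable matrix, with some loss in the exponents. Nothing is assumed on the discontinuities. To our knowledge it was not known, for $n\ge3$, that even one of the three holds on a subset of the elliptic matrices that is dense for the $L^\infty$ norm.

\subsection{Notation and statement of the main results}
Let $n\ge3$ and let $\Omega\subset\R^n$ be a bounded connected Lipschitz domain. Let $A_0$ be a measurable real symmetric matrix with $\kappa^{-1}I\le A_0\le\kappa I$ on $\Omega$.

Fix $\psi\in C_c^\infty((-1,1)^n)$ with $\psi\ge0$ and $\sum_{\nu\in\Z^n}\psi(\cdot-\nu)=1$. For $\iota=(j,\nu)$ with $j\ge1$, we call $\psi_\iota(x)=\psi(2^jx-\nu)$ a \emph{bump of size} $2^{-j}$. Fix $\sigma\in(0,1]$, let $g=(g_\iota)$ be independent variables, with $g_\iota$ uniform on $[-\sigma/j!,\sigma/j!]$, and set
\begin{equation}\label{model}
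b=\sum_\iota g_\iota\psi_\iota,\qquad A=A_g=e^bA_0,\qquad L=L_g=-\dive(A\nabla).
\end{equation}
For all $g$ and $m$ we have $\norm b_{C^m}\le C_m\sigma$. We realize $L$ on $L^2(\Omega)$ with Dirichlet conditions, and $E_\lambda$ denotes the span of the eigenfunctions with eigenvalue at most $\lambda$. A norm without index is that of $L^2$.

\begin{theorem}\label{thS}
Almost surely, for every nonempty open $\omega\subset\Omega$ and every $a\in(\frac n{2n-2},1)$, there is $C$ such that
\begin{equation}\label{spec}
\norm u\le e^{C\lambda^a}\norm u_{L^2(\omega)},\qquad u\in E_\lambda,\quad\lambda\ge1 .
\end{equation}
Consequently, for all $T>0$ and $y_0\in L^2(\Omega)$ there is $f\in L^2((0,T)\times\omega)$ such that the solution of $\partial_ty+Ly=\mathbf 1_\omega f$, $y(0)=y_0$, vanishes at time $T$, and $\norm f\le C\exp(CT^{-a/(1-a)})\norm{y_0}$.
\end{theorem}

For a single frequency we recover the exponent $1/2$ of the smooth theory.

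\begin{theorem}\label{thQ}
There is $\gamma=\gamma(n,\kappa)$ such that, almost surely, for every nonempty open $\omega\subset\Omega$ there is $C$ with
\begin{equation}\label{quasi}
\norm v\le \exp\big(C(1+\sqrt z)\log^\gamma(2+z)\big)\big(\norm{(L-z)v}+\norm v_{L^2(\omega)}\big)
\end{equation}
for all $z\ge0$ and $v\in D(L)$. Consequently, if $\chi\in L^\infty(\Omega)$ is nonnegative and $\inf_\omega\chi>0$, the solutions of $\partial_t^2y+Ly+\chi\partial_ty=0$ satisfy, for large $t$,
\[
\norm{(y,\partial_ty)(t)}_{H^1_0\times L^2}\le C\,\frac{(\log\log t)^\gamma}{\log t}\,\norm{(y,\partial_ty)(0)}_{D(L)\times H^1_0}.
\]
\end{theorem}

\begin{theorem}\label{thU}
Almost surely the following holds. If $G\subset\Omega$ is open and connected, and $u\in H^1_{\rm loc}(G)$ solves $\dive(A\nabla u)=0$ and vanishes on a nonempty open set, then $u=0$.
\end{theorem}

\begin{rem}
The perturbation does not depend on time and adds no lower-order term. It preserves isotropy, membership in $BV$, and the jump set. We have $\log A=\log A_0+bI$, and the law of $b$ does not depend on $A_0$. So ``almost every'' has the meaning of prevalence \cite{HSY} for $\log A$ in the space of bounded measurable symmetric matrices.
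\end{rem}

\begin{rem}
Filonov's example shows that all three theorems need an exceptional set in general, the third one also by \cite{Mi}. Moreover they cannot come from a Carleman estimate. If $u$ is Miller's solution for $A_0$, then $|L_gu|\le C|\nabla u|$ for \emph{every} $g$. Hence no estimate implying unique continuation for such inequalities, as that of \cite{LL} does, holds for any $L_g$. We therefore do not prove a Carleman estimate for $BV$ matrices; we obtain its main consequences without it, almost surely. We do not know whether \eqref{spec} holds with $a=1/2$.
\end{rem}

\subsection{Sketch of the proof}
Suppose that a normalized function $u$ falls to the size $e^{-M}$ somewhere, and that $u$ is described by $d$ parameters. Let $\mu$ be slightly larger than $\log M$. Call a small ball \emph{good} if $\sup|u|$ grows by a factor $e^\mu$ when the ball is doubled, but not by much more on a larger dilate.

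\smallskip\noindent{\bf Step 1: a good ball is a constraint.}
The smallness of $u$ near the center is a coincidence, which one bump can destroy. We prove this using only the De Giorgi--Nash theory.

\smallskip\noindent{\bf Step 2: the constraints are independent.}
If $u$ has comparable size on $k$ separated good balls, a fixed proportion of these constraints are independent. They have probability $e^{-ck\mu}$, whereas a net for $u$ has only $e^{Cd\mu}$ points. So, almost surely, there are at most $Cd$ good balls at each level, and at most $K=CdM/\mu$ in all.

\smallskip\noindent{\bf Step 3: few good balls, little decay.}
Along a typical curve, $\log|u|$ then varies by about $\mu K^{1/n}$ at most. This forces $M\lesssim\mu\, d^{1/(n-1)}$, up to logarithms.

\smallskip\noindent{\bf Step 4: counting parameters.}
For sums of eigenfunctions $d\approx\lambda^{n/2}$, which gives Theorem~\ref{thS}. For quasimodes we show that $d\approx\lambda^{(n-1)/2}$. For local solutions $d\approx M^{n-1}$. This last case is critical, and we conclude by an Osgood-type summation over $M$.

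\smallskip
Playing a net against a small-ball probability is standard for random matrices \cite{RV}. Step~2 can also be seen as a quantitative form of the transversality used for generic eigenfunctions by K.~Uhlenbeck \cite{Uh}. Random potentials were used to bound singular values from below by J.~Sj\"ostrand \cite{Sj}, and to prove unique continuation on $\Z^2$ by J.~Ding and C.~Smart \cite{DS}.

\subsection{Explaining the choice of the perturbation}
Multiplying $A$ by $1+t\psi_\iota$ changes an average of $u$, to first order, by a multiple of $t\int\psi_\iota A\nabla u\cdot\nabla h$, where $h$ is a Green potential. For a rough matrix, nothing is known pointwise about this integrand. However, testing $Lu=0$ against $\chi(h)u$ gives
\[
\int\chi'(h)\,u\,A\nabla u\cdot\nabla h=-\int\chi(h)\,A\nabla u\cdot\nabla u .
\]
So the integrand cannot be weakly small near a closed level set of $h$, unless $u$ is nearly constant inside. This identity is the reason for perturbing $A_0$ by a scalar factor.

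\section{Framework}

\subsection{Presentation}
All functions are real; complex ones are split into real and imaginary parts. The large parameters are
\[
M=2^i,\qquad \mu=i\,\log i\,\log\log i,\qquad i\in\mathbb N\ \text{large},
\]
and we put $\theta=1/100$. For fixed $p$, we have $M^p=e^{o(\mu)}$, and $j!=e^{o(\mu)}$ whenever $2^j\le M^p$. Also $\sum_i1/\mu=\infty$. In Sections 2--4 constants never depend on $M$ or $g$. The exponents in $\mu^{\pm C}$, and the exponents $\gamma_1,\dots,\gamma_4$ below, depend only on $n$ and $\kappa$. The $\gamma_j$ are chosen large, in this order.

We treat three settings together. Each involves open sets $O'\subset O$, a Hilbert space $\H$, a space $X\subset H^1(O;\H)$, and a set of at most $e^{5M}$ operators $\T$ on $\H$. It also involves numbers $R$, $r_*$ and $d\ge M$. We write $\L=\L_g=L_g-\T:X\to H^{-1}(O;\H)$.

\smallskip\noindent{\bf (U) Local solutions.}
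Here $O'$ is a ball, and $O\Subset\Omega$ is the concentric ball of twice the radius. We take $\H=\R$, $X=H^1(O)$, $\T=0$, $r_*=1$ and $d=CM^{n-1}$, and $R$ is a large constant. We call $\T=0$ \emph{admissible} for all $g$.

\smallskip
In the two other settings, $O=O'=\Omega$, $X=H^1_0(\Omega;\H)$, $R=\mu^{\gamma_1}$ and $r_*=\lambda^{-1/2}$, with $\lambda\le M^2$ as follows.

\smallskip\noindent{\bf (S) Sums of eigenfunctions.}
Fix $a\in(\frac n{2n-2},1)$ and let $\lambda=M^{1/a}$, $d=C(R\lambda)^{n/2}$. We take $\H=\ell^2$ and $\T=\Lambda S$, where $S(u_0,u_1,\dots)=(u_1,u_2,\dots)$ and $\Lambda\in[2\lambda,3\lambda]\cap\lambda^{-n}\Z$. It is admissible if $\dist(\Lambda,\operatorname{spec}L)\ge\lambda^{-n}/2$. Since $\dim E_{4\lambda}\le C\lambda^{n/2}$, some $\T$ is admissible for each $g$.

\smallskip\noindent{\bf (Q) Quasimodes.}
Let $\sqrt\lambda=M\mu^{-\gamma_4}$ and $d=\mu^{\gamma_2}\lambda^{(n-1)/2}$. We take $\H=\R$ and $\T=z\in[0,\lambda]\cap e^{-4M}\Z$. It is admissible if at most $d$ eigenvalues, counted with multiplicity, lie within $e^{-\theta\mu}$ of $z$.

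\begin{lem}\label{cluster}
In setting (Q), almost surely, every $\T$ is admissible for all large $M$.
\end{lem}

For $Y\subset O'$ we put $d_Y=0$ in (U) and (S). In (Q) we put $d_Y=\mu^{\gamma_2}N(Y)$, where $N(Y)$ is the number of cubes of the lattice $\lambda^{-1/2}\Z^n$ that meet $Y$. Below, $L^{-1}$ is the Dirichlet inverse on $O$.

\begin{lem}\label{linear}
Let $\T$ be admissible and $M$ large.

{\rm(a)} There is a subspace $\mathcal N\subset X$ of dimension at most $d$ such that, for all $W\in X$,
\[
\dist_{H^1(O')}(W,\mathcal N)\le e^{2\theta\mu}\norm{\L W}_{H^{-1}}+e^{-3M}\norm W_X .
\]

{\rm(b)} For each open $Y\subset O'$ there is $E\subset L^2(Y)$, of dimension at most $d+d_Y$, with the following property. To each $f\in L^2(Y;\H)$ orthogonal to $E\otimes\H$ corresponds, linearly, some $H\in H^1_0(O;\H)$ such that
\begin{gather}
\norm{\nabla(H-L^{-1}f)}\le CR^{-1}\norm f_{H^{-1}}+e^{-\mu/2}\norm f,\label{near}\\
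\Big|\int\ps fW-\ps{\L W}H\Big|\le e^{-3M}\norm f\,\norm W_X\qquad\text{for all }W\in X.\label{dual}
\end{gather}
In setting (U) we have $H=L^{-1}f$.
\end{lem}
Both lemmas are proved in Section~\ref{app2}.

\subsection{Good balls}
Let $C_0\ge10$ be the integer fixed in Section~\ref{single} and $C_1=4C_0+1$. We always have $10C_0\le R\le M$. For a continuous function $F$ on $O'$, set
\[
\varphi(x,r)=\sup\{F(y):\ y\in O',\ |y-x|\le r\}.
\]
The \emph{level} of the ball $B(x,r)$ is $\varphi(x,2r)$. The ball is \emph{$\tau$-steep} if the first inequality below holds, and \emph{$\tau$-good} if both hold:
\[
\varphi(x,2r)\ge\varphi(x,r)+\tau,\qquad \varphi(x,C_0r)\le\varphi(x,2r)+C_1\tau .
\]
A \emph{$p$-packing} is a family of balls, with radii in $[M^{-p},r_*/R]$, whose concentric $R$-fold dilates are disjoint and contained in $O'$.

We call $U\in X$ a \emph{normalized solution} if
\[
\norm U_X\le1,\qquad \sup_O|U|\le1,\qquad \sup_O|\L U|\le e^{-3M}.
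\]
Steepness then refers to $F=\max(\log|U|,-M)$. The core of the paper is the following counting estimate.

\begin{pro}\label{count}
Fix one of the settings, and $p\ge1$. Almost surely the following holds for all large $M$, all admissible $\T$ and all normalized solutions $U$. Suppose that $k$ balls form a $p$-packing, are $\mu$-good, and have their levels in an interval of length $\theta\mu$. If $Y$ is their union, then $k\le C(d+d_Y)$.
\end{pro}

\section{An estimate in a single good ball}\label{single}

Let $U$ be a normalized solution and let $B(x,r)$ be a $\mu$-good ball of a $p$-packing. Choose a dyadic cube $q\subset B(x,r)$ with side at least $c_nr$. Put $B=B(x,Rr)$ and define
\begin{equation}\label{fh}
f=r^{(n-2)/2}|q|^{-1}\mathbf 1_q,\qquad h\in H^1_0(B),\quad Lh=f\ \text{ in }B.
\end{equation}
By Sobolev's inequality $\norm{\nabla h}\le C$. We write $\ps{A\nabla U}{\nabla H}=\sum A_{jl}\ps{\partial_lU}{\partial_jH}_\H$.

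\begin{lem}\label{local}
For large $M$ there is a unit vector $e\in\H$ with the following property. Let $c\in\H$ and $Z\in H^1(B;\H)$ satisfy $\norm{\nabla Z}_{L^2(B)}\le R^{-1/3}|\ps ce|$, with $\ps ce\ne0$. In setting (U) assume also that $LZ=0$ in $B$. Then there are a bump $\psi_\iota$, of size at least $M^{-p-1}$ and supported in $B(x,C_0r)$, and a number $\alpha\in[e^{\varphi(x,2r)},e^{\varphi(x,C_0r)}]$, such that
\[
\norm{\nabla U}_{L^2(\supp\psi_\iota)}\le\mu^C\alpha r^{\frac{n-2}2},\qquad
\Big|\int\psi_\iota\ps{A\nabla U}{\nabla(hc+Z)}\Big|\ge\mu^{-C}\alpha r^{\frac{n-2}2}|\ps ce| .
\]
\end{lem}

\begin{proof}
We rescale to $x=0$, $r=1$. The exponents $C$ in this proof do not depend on $\gamma_1$. By the Green function bounds of Section~\ref{app1}, $h$ has a uniform H\"older bound on $B_{C_0}$ and $h\ge8c_1>0$ on $B_3$. We fix $C_0$ so that $h\le2c_1$ outside $B_{C_0/2}$.

Let $\tilde h=h+\zeta$, where the scalar function $\zeta$ has H\"older norm and $H^1$ norm at most $c_1$ on $B_{C_0}$. We first find $\psi_\iota$ and $\alpha$ such that the first inequality of the lemma holds and
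\begin{equation}\label{claim}
\Big|\int\psi_\iota\Gamma\Big|_\H\ge\mu^{-C}\alpha,\qquad\text{where }\Gamma=A\nabla U\cdot\nabla\tilde h .
\end{equation}

\emph{Choice of a level set.} For $3c_1<t<7c_1$, let $D_t$ be the component of $\{\tilde h>t\}\cap B_{C_0}$ containing $B_3$. It lies in $\overline B_{C_0/2}$. Since the ball is good, $\sup_{D_t}|U|$ varies with $t$ by a factor at most $e^{C_1\mu}$. So, with $\eta$ a small multiple of $1/\mu$, there is $t$ such that
\[
\sup_{D_{t-4\eta}}|U|\le2\alpha,\qquad\text{where }\alpha=\sup_{D_t}|U|.
\]
Choose $s=\mu^{-C}$ so that $\tilde h$ oscillates by less than $\eta$ on balls of radius $s$. Such a ball centered in $D_{t'}$ is contained in $D_{t'-\eta}$.

Before rescaling we have $r^2\norm\T\le3\mu^{-2\gamma_1}$, and $\alpha\ge e^{-M}$. Hence $|LU|\le\mu^{-\gamma_1}\alpha$ on $D_{t-4\eta}$. The Caccioppoli and De Giorgi estimates on balls of radius $s$ then bound by $\mu^C\alpha$ both $\norm{\nabla U}_{L^2(D_{t-3\eta})}$ and the H\"older norm of $U$ on $D_{t-3\eta}$.

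\emph{A lower bound for the energy.} Steepness gives $|U(0)|\le e^{-\mu}\alpha$. The connected set $D_t$ is covered by $Cs^{-n}$ balls of radius $s/4$ centered in it. On one of them the oscillation of $U$ is therefore at least $cs^n\alpha$. By \eqref{DG} and Poincar\'e's inequality, this oscillation is at most $Cs^{1-n/2}\norm{\nabla U}_{L^2(D_{t-\eta})}+C\mu^{-\gamma_1}\alpha$. For $\gamma_1$ large we get $\norm{\nabla U}_{L^2(D_{t-\eta})}\ge\mu^{-C}\alpha$.

\emph{Choice of a bump.} Let $\chi$ be smooth and nondecreasing, with $\chi=0$ below $t-2\eta$, $\chi=1$ above $t-\eta$, and $|\chi^{(j)}|\le C\eta^{-j}$ for $j\le2$. Testing the equation against $\mathbf 1_{D_{t-2\eta}}\chi(\tilde h)U\in H^1_0$ gives, for $\gamma_1$ large,
\[
\Big|\int\ps w\Gamma\Big|\ge\mu^{-C}\alpha^2,\qquad w=\mathbf 1_{D_{t-2\eta}}\chi'(\tilde h)U .
\]
Since $\chi'(\tilde h)=0$ on $\partial D_{t-2\eta}$, the function $w$ has H\"older norm at most $\mu^C\alpha$ on $\R^n$. Also $\norm\Gamma_{L^1(D_{t-3\eta})}\le\mu^C\alpha$.

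Take the bumps of one size, comparable to $\mu^{-C'}$ in the rescaled variables, and let $y_\iota$ be their centers. Those with $w(y_\iota)\ne0$ are supported in $D_{t-3\eta}$. If $C'$ is large, replacing $w$ by $\sum w(y_\iota)\psi_\iota$ changes $\int\ps w\Gamma$ by less than half. The sum has at most $\mu^C$ terms, so one of them satisfies \eqref{claim}.

\emph{Conclusion.} In (U) take $e=1$ and $\zeta=(Z-Z(0))/c$. As $LZ=0$, the required bounds on $\zeta$ hold if the constant $R$ is large, and \eqref{claim} is the assertion. In (S) and (Q) take $\zeta=0$, and let $e$ be the direction of $\int\psi_\iota\Gamma$. The term $hc$ contributes at least $\mu^{-C}\alpha|\ps ce|$. The term $Z$ contributes at most $\mu^C\alpha R^{-1/3}|\ps ce|$, which is negligible for $\gamma_1$ large.
\end{proof}

\section{Proof of the counting estimate}

Suppose that $k$ balls, indexed by $Q$, satisfy the hypotheses of Proposition~\ref{count}, and that $k\ge C(d+d_Y)$ with $C$ large. Note that $k\le M^C$. We use the notation $B_Q,q_Q,f_Q,h_Q,e_Q$ of Section~\ref{single}, and extend $h_Q$ by zero.

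\subsection{Decoupling the balls}
Write $L^{-1}f_Q=h_Q+z_Q$. Then $z_Q\in H^1_0(O)$ solves $Lz_Q=0$ in every ball $B_{Q'}$, including $B_Q$. By local boundedness and Sobolev's inequality,
\[
\int A\nabla z_Q\cdot\nabla z_Q=\int f_Qz_Q\le CR^{-\frac{n-2}2}\norm{z_Q}_{L^{2n/(n-2)}}\le CR^{-1/2}\norm{\nabla z_Q}.
\]
So the quadratic form $c\mapsto\norm{\nabla\sum c_Qz_Q}^2$ on $\R^k$ has trace at most $Ck/R$. At most $k/8$ of its eigenvalues exceed $8C/R$. Let $E$ be given by Lemma~\ref{linear}(b); its dimension is at most $k/8$. Hence there is a subspace $\mathcal K\subset\R^k$, of dimension at least $3k/4$, on which this form is at most $8C|c|^2/R$ and $\sum c_Qf_Q\perp E$.

Both properties pass to $c\in\mathcal K\otimes\H\subset\H^k$. For such $c$, put $f_c=\sum f_Qc_Q$ and let $H_c$ be given by Lemma~\ref{linear}(b). We have $\norm{f_c}_{H^{-1}}\le C|c|$ and $\norm{f_c}\le M^C|c|$. Thus \eqref{near} yields
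\begin{equation}\label{far}
H_c=\sum_Qh_Qc_Q+Z_c,\qquad\norm{\nabla Z_c}^2\le C|c|^2/R .
\end{equation}
In (U), moreover, $LZ_c=0$ in each $B_Q$.

\subsection{A triangular matrix}
Let $\Pi$ be the orthogonal projection of $\H^k$ onto $\mathcal K\otimes\H$. Let $I:\R^k\to\H^k$ be the isometry $s\mapsto(s_Qe_Q)$. The matrix $P=I^*\Pi I$ satisfies $0\le P\le1$ and $\operatorname{tr}P=\dim\mathcal K\ge3k/4$. So at least $k/2$ of its eigenvalues are $\ge1/2$. Let $\mathcal V$ be the image under $\Pi I$ of the corresponding spectral subspace. For $c=\Pi Is\in\mathcal V$ we have $|c|^2=\ps{Ps}s$ and $I^*c=Ps$. Hence
\[
\dim\mathcal V\ge k/2,\qquad\sum_Q\ps{c_Q}{e_Q}^2\ge|c|^2/2\quad\text{for }c\in\mathcal V.
\]
Let $c\in\mathcal V$ be a unit vector. By this inequality and \eqref{far}, there is $Q$ with
\[
\ps{c_Q}{e_Q}^2\ge\frac1{4k}+\frac R{4C}\norm{\nabla Z_c}_{L^2(B_Q)}^2 .
\]
Lemma~\ref{local} applies to this ball. It gives a bump $\psi_\iota$ and a number $\alpha$ such that
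\begin{equation}\label{detect}
\norm{\nabla U}_{L^2(\supp\psi_\iota)}\le M^C\alpha,\qquad\Big|\int\psi_\iota\ps{A\nabla U}{\nabla H_c}\Big|\ge M^{-C}\alpha .
\end{equation}

We now choose successively unit vectors $c^l\in\mathcal V$, bumps $\psi_l$ and numbers $\alpha_l$ satisfying \eqref{detect}. At each step we require that $\int\psi_{l'}\ps{A\nabla U}{\nabla H_{c^l}}=0$ for all $l'<l$. These are $l-1$ linear conditions on $c^l$, so we can make $\lceil k/2\rceil$ steps. The bumps obtained are distinct.

Let $\log\alpha_0>-M$ be the lowest level of the balls. Then $\alpha_0\le\alpha_l\le\alpha_0e^{(C_1+1)\mu}$, and $|U|\le\alpha_0e^{(\theta-1)\mu}$ on $Y$. For a suitable constant $C_2$, we can keep $m=\lceil k/C_2\rceil$ indices for which $\alpha_l\in[\alpha,\alpha e^{\theta\mu}]$, with a common $\alpha\ge\alpha_0$. We renumber them, and may assume that $m\ge5d$.

Put $V=U/\alpha$, $Y_0=\bigcup q_Q$, $\Sigma=\bigcup\supp\psi_l$ and $(f_l,H_l)=(f_{c^l},H_{c^l})$. We have shown that
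\begin{gather}
\norm V_X\le e^M,\quad\norm{\L_gV}_{H^{-1}}\le e^{-M},\quad\norm{\nabla V}_{L^2(\Sigma)}\le e^{2\theta\mu},\quad\norm V_{L^2(Y_0)}\le e^{(2\theta-1)\mu},\label{c1}\\
f_l\in L^2(Y_0;\H)\text{ and }H_l\in H^1_0(O;\H)\text{ have norms}\le e^{\theta\mu}\text{ and satisfy \eqref{dual}},\label{c2}\\
|\det J|\ge e^{-\theta\mu m},\qquad\text{where }J_{ll'}=\int\psi_{l'}\ps{A_g\nabla V}{\nabla H_l}.\label{c3}
\end{gather}
The last bound holds because $J$ is triangular.

\subsection{The probability estimate}
Fix $\T$, the $k$ cubes and the $m$ bumps. Call $g$ \emph{exceptional} if $\T$ is admissible for $g$ and some $(V,(f_l),(H_l))$ satisfies \eqref{c1}--\eqref{c3}. This event is the projection of a Borel subset of a Polish space, so it is universally measurable. We claim that its probability is at most $e^{-0.3\,m\mu}$.

Condition on all coordinates of $g$ except those of the $m$ bumps. Put $\rho=e^{-\mu/2}$. Each remaining coordinate ranges over an interval longer than $\rho$, so their range splits into boxes with sides in $[\rho,2\rho]$. It is enough to bound the relative measure of the exceptional set in one box. If $g$ and $g'$ lie in the box and differ by $t\in\R^m$, then
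\[
A_g-A_{g'}=(e^\beta-1)A_{g'},\qquad\beta=\sum t_l\psi_l,\qquad|\beta|\le2m\rho,\qquad\supp\beta\subset\Sigma .
\]

Fix an exceptional point $g_0$ of the box, and let $\mathcal N$ be its space from Lemma~\ref{linear}(a). For any $g$ in the box and any $V$ satisfying \eqref{c1}, we have $\norm{\L_{g_0}V}_{H^{-1}}\le Cm\rho e^{2\theta\mu}$. Thus $\dist_{H^1(O')}(V,\mathcal N)\le\rho e^{5\theta\mu}$. So $\nabla V|_\Sigma$ lies within $\rho e^{5\theta\mu}$ of a ball of radius $2e^{2\theta\mu}$ in a fixed space of dimension at most $d$. The tuples $(g,V,(f_l),(H_l))$ therefore split into at most $\rho^{-d}$ classes, in each of which $\norm{\nabla(V-V')}_{L^2(\Sigma)}\le\rho e^{6\theta\mu}$.

In a given class choose one tuple $(g',V',(f'_l),(H'_l))$, with matrix $J'$. Let $(g,V,\dots)$ be any member of the class. Apply \eqref{dual}, for the operator $\L_{g'}$ and the pair $(f'_l,H'_l)$, to $W=V$. The terms $\int\ps{f'_l}V$ and $\ps{\L_gV}{H'_l}$ are small by \eqref{c1}, and we obtain
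\[
\Big|\int(e^\beta-1)\ps{A_{g'}\nabla V}{\nabla H'_l}\Big|\le2\rho^2e^{3\theta\mu}.
\]
Replacing $e^\beta-1$ by $\beta$ costs $Cm^2\rho^2e^{3\theta\mu}$. Replacing $V$ by $V'$ costs $Cm\rho^2e^{7\theta\mu}$. Hence $|(J't)_l|\le\rho^2e^{8\theta\mu}$ for all $l$. By \eqref{c3}, these $t$ fill a proportion at most $(2\rho e^{9\theta\mu})^m\le e^{-0.4\,m\mu}$ of the box. The number of classes is at most $\rho^{-d}\le e^{0.1\,m\mu}$, and the claim follows.

Finally, there are at most $e^{5M}M^{C(k+m)}=e^{o(m\mu)}$ choices of $\T$, the cubes and the bumps, because $M\le d\le m$ and $k\le C_2m$. We sum over these choices, over $k\ge d$ and over $i$. The sum converges, and the Borel--Cantelli lemma proves Proposition~\ref{count}.\qed

\section{Proof of the main theorems}

We fix $g$ for which the conclusions of Lemma~\ref{cluster} and Proposition~\ref{count} hold for all integers $p$, all rational $a$, and all balls $O'$ with rational center and radius. In (U) and (S) we cut $[-M,0]$ into intervals of length $\theta\mu$. This shows that, for large $M$,
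\begin{equation}\label{K}
\text{every $p$-packing by $\mu$-good balls has at most $CdM/\mu$ members.}
\end{equation}

\subsection{From good balls to oscillation}
This subsection is deterministic. Let $F$ be continuous on a bounded open set $O'$, with oscillation at most $M$. Let $\tau\ge2$, $r_*\le1$ and $\eps=M^{-p}$. Put
\[
r_0(x)=\min\big(r_*,\dist(x,\partial O')\big)/4R .
\]

\begin{lem}\label{scale}
Suppose that every $(p+2)$-packing by $\tau$-good balls has at most $K\ge1$ members. There is a $1$-Lipschitz function $\varrho$, with $0<\varrho\le r_0$, such that the continuous function $\Phi(x)=\varphi(x,\varrho(x)/4)\ge F(x)$ has the following properties.

{\rm(i)} $|\{\varrho<\min(s,r_0)\}|\le CK(Rs)^n$ for all $s>0$. Hence, for measurable $E\subset O'$,
\[
\int_E\frac{dx}\varrho\le\int_E\frac{dx}{r_0}+CRK^{1/n}|E|^{1-1/n}.
\]

{\rm(ii)} $\Phi(x)\le\varphi(x,\eps)+\tau\log_2(1/\eps)$.

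{\rm(iii)} Along an arc on which $\varrho\ge4\eps$, the oscillation of $\Phi$ is at most $\tau(1+9\int ds/\varrho)$.
\end{lem}

\begin{proof}
We first use a point-selection argument. Let $B(x_1,r)$ be steep, with $B(x_1,Rr)\subset O'$, and put $r_j=r/j^2$. Suppose that $B(x_j,r_j)$ is steep but not good. Join $x_j$ to a point of $\overline B(x_j,C_0r_j)$ where $F$ is maximal, by $4C_0$ equal steps $y_0=x_j,y_1,\dots,y_{4C_0}$. The steps have length at most $r_{j+1}$, so
\[
\varphi(y_{l+1},r_{j+1})\le\varphi(y_l,2r_{j+1}).
\]
The sequence $\varphi(y_l,r_{j+1})$ starts below $\varphi(x_j,2r_j)$ and ends above $\varphi(x_j,2r_j)+C_1\tau$. It increases by less than $\tau$ after each non-steep ball. Hence some $B(y_l,r_{j+1})$ with $l<4C_0$ is steep, and the last such ball has level at least $\varphi(x_j,2r_j)+\tau$. We call its center $x_{j+1}$. Since the levels increase, the process stops with $j\le M$. It ends at a good ball, with radius in $[r/M^2,r]$ and center within $2C_0r$ of $x_1$.

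Now define
\[
\varrho(x)=\min\Big(r_0(x),\ \inf\{r+|x-y|:\ y\in O',\ r\ge\eps,\ B(y,r)\text{ steep}\}\Big).
\]
If $\varrho(x)<s'=\min(s,r_0(x))$, the selection gives a good ball with radius in $[\eps/M^2,s']$ whose $R$-fold dilate lies in $B(x,2Rs')\subset O'$. So a $4Rs$-separated set of such points $x$ has at most $K$ elements. This proves the first part of (i). The second part is the usual consequence of a weak $L^n$ bound.

No ball $B(x,r)$ with $\eps\le r<\varrho(x)$ is steep, which gives (ii). Let $|x-x'|\le\varrho(x)/8$, with $\varrho\ge4\eps$ at both points. Then $B(x',\varrho(x')/4)\subset B(x,\varrho(x)/2)$, and the same holds with $x$ and $x'$ exchanged. Hence $|\Phi(x)-\Phi(x')|\le\tau$. Cutting the arc into steps of length $\varrho/8$ gives (iii).
\end{proof}

\begin{lem}\label{chain}
Let $O'$ be a bounded connected Lipschitz domain, $\omega\subset O'$ a nonempty open set, and $p_0\ge1$. There is $p=p(p_0,n)$ such that the following holds for large $M$. Assume the hypothesis of Lemma~\ref{scale}, with $K\le M^{p_0}$ and $r_*\ge1/M$. If $F\ge F_0$ on a ball $B(x_*,M^{-p_0})\subset O'$, then
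\[
\sup_\omega F\ge F_0-C\tau R\,(K^{1/n}+r_*^{-1})\log M,\qquad C=C(O',\omega,p_0).
\]
\end{lem}

\begin{proof}
Put $\delta=M^{-p_0}$. A Lipschitz domain is a John domain. So there is a $1$-Lipschitz curve $\xi:[0,t_1]\to O'$ from $x_*$ to a fixed point of $\omega$, with $\dist(\xi(t),\partial O')\ge2c(t+\delta)$. Here $t_1\ge1$ and $c>0$ depend only on $O'$ and $\omega$.

Consider the curves $\xi_v(t)=\xi(t)+c(t+\delta)v$, with $v$ uniform in the unit ball. For $c$ small they start in $B(x_*,\delta)$ and end in a fixed compact subset of $\omega$. For each $t$, the point $\xi_v(t)$ is uniform in a ball of radius $c(t+\delta)$. By (i), the mean of $\int dt/\varrho(\xi_v(t))$ is at most $CR(K^{1/n}+r_*^{-1})\log M$.

For $p$ large we have $r_0>5\eps$ on all these curves. A curve that meets $\{\varrho<4\eps\}$ spends time at least $\eps/2$ in $\{\varrho<5\eps\}$. By (i), this has probability at most $CKR^n\eps^{n-1}\delta^{-n}$, which is below $1/4$ for $p$ large. So some curve avoids $\{\varrho<4\eps\}$ and has $\int dt/\varrho$ at most twice the mean. We apply (iii) along it and (ii) at its endpoint.
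\end{proof}

\subsection{Sums of eigenfunctions}\label{sums}
We prove Theorem~\ref{thS}. Work in (S), with $\T=\Lambda S$ admissible. Let $u\in E_\lambda$ with $\norm u=1$, and put
\[
U=\lambda^{-n}\,(u,\ \Lambda^{-1}Lu,\ \Lambda^{-2}L^2u,\dots).
\]
Then $LU=\Lambda SU$. By \eqref{weyl} and $\Lambda\ge2\lambda$, $U$ is a normalized solution, and $\norm U\ge\lambda^{-n}$.

By Sobolev's inequality, the $L^2$ norm of $U$ on the boundary layer of width $\delta$ is at most $C\delta^{1/n}$. So $|U|\ge M^{-C}$ at some point at distance at least $M^{-C}$ from $\partial\Omega$. By \eqref{DG}, $F\ge-C\log M$ on a ball of radius $M^{-p_0}$ in $\Omega$, for a fixed $p_0$.

Take a ball $\omega'\Subset\omega$ and apply Lemma~\ref{chain}, with $\tau=\mu$ and $K=CdM$ from \eqref{K}. The loss is at most $\mu^C\lambda^{1/2}M^{1/n}$. This is $o(M)$, because $\frac1{2a}+\frac1n<1$. Hence $\sup_{\omega'}|U|\ge e^{-M/2}$. By \eqref{DG} the H\"older norm of $U$ near $\omega'$ is at most $M^C$, so $\norm U_{L^2(\omega')}\ge e^{-CM}$. Since $\norm{\Lambda^{-l}L^lu}\le2^{-l}$, it follows that
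\begin{equation}\label{power}
\norm{L^lu}_{L^2(\omega')}\ge e^{-CM}\quad\text{for some }l\le CM.
\end{equation}

It remains to return to $u$. The function $G(t)=\cos(t\sqrt L)u|_{\omega'}$ is entire, with norm at most $e^{|t|\sqrt\lambda}$ in $L^2(\omega')$. By finite speed of propagation, $\norm{G(t)}\le\norm u_{L^2(\omega)}$ for $t\in[-t_0,t_0]$, where $t_0>0$ is fixed. Apply the two-constants theorem in the disc $|t|<2t_0$ slit along this segment. It gives $\norm{G(t)}\le e^{2t_0\sqrt\lambda}\norm u_{L^2(\omega)}^\vartheta$ for complex $|t|\le t_0$, with a fixed $\vartheta>0$. By Cauchy's inequalities,
\[
\norm{L^lu}_{L^2(\omega')}\le(2l)!\,t_0^{-2l}e^{2t_0\sqrt\lambda}\norm u_{L^2(\omega)}^\vartheta .
\]
With \eqref{power} we obtain $\norm u_{L^2(\omega)}\ge e^{-CM\log M}$.

This holds for $\lambda=2^{i/a}$, for all large $i$ and each rational $a\in(\frac n{2n-2},1)$. The spaces $E_\lambda$ increase with $\lambda$, and the logarithm is absorbed by raising $a$. This proves \eqref{spec}. The controllability statement follows from the Lebeau--Robbiano theorem recalled in Section~\ref{app1}.\qed

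\subsection{Quasimodes}
We prove Theorem~\ref{thQ}. Work in (Q) and put $\tau=\mu^{\gamma_3}$. To absorb the term $d_Y$, we show that good balls come in large groups.

\begin{lem}\label{two}
Fix $p$. For large $M$ and every normalized solution, every $p$-packing by $\tau$-good balls has at most $CdM$ members.
\end{lem}

\begin{proof}
Let $B(x,r)$ belong to the packing. Since $\varphi(x,4r)-\varphi(x,2r)\le C_1\tau<M$, there is $s\in[2r,3r]$ with $\varphi(x,s+r/M)\le\varphi(x,s)+1$. Apply \eqref{DG} on $B(y,r/M)$, where $y$ maximizes $|U|$ on $\overline B(x,s)$. We find a ball of radius $cr/M$ in $B(x,4r)$ on which $F\ge\varphi(x,r)+\tau-1$.

Rescale $B(x,4r)$ to $B_4$. Apply Lemma~\ref{chain} there to $\max(F,\varphi(x,r))$, with $\omega=B_1$, $r_*=1$, $p_0=2$ and steepness parameter $\mu$. If $K$ is the largest size of a packing by $\mu$-good balls, then either $K>M$ or $\tau-1\le C\mu R(K^{1/n}+1)\log M$. In both cases $K\ge\tau^n\mu^{-C}$, where $C$ does not depend on $\gamma_3$.

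These balls are also $\mu$-good for $F$, and their levels lie in an interval of length $(C_1+1)\tau$. Fix a partition of $[-M,0]$ into at most $M$ intervals of length at most $\theta\mu$. One of these intervals contains the levels of at least $\tau^{n-1}\mu^{-C}$ of the small balls. We assign that interval to $B(x,r)$.

Suppose that $K'$ members of the packing are assigned the same interval. Their small balls together form a $p'$-packing, with $p'$ fixed. Its union $Y$ satisfies $N(Y)\le CK'$. Proposition~\ref{count} gives
\[
K'\tau^{n-1}\mu^{-C}\le C(d+\mu^{\gamma_2}K').
\]
For $\gamma_3$ large this implies $K'\le Cd$. We sum over the intervals.
\end{proof}

Given $z\ge0$, take the least sufficiently large $M$ with $z\le\lambda$. Then $M\le C(1+\sqrt z)\log^\gamma(2+z)$. Write $v=u+v'$, where $u$ is the spectral projection of $v$ on $[z-e^{-4M},z+e^{-4M}]$. Then $\norm{v'}\le e^{4M}\norm{(L-z)v}$.

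If $u\ne0$, choose $\T$ within $e^{-4M}$ of $z$. It is admissible by Lemma~\ref{cluster}, and $U=\lambda^{-n}u/\norm u$ is a normalized solution by \eqref{weyl}. We argue as in Section~\ref{sums}, now with $\tau$-good balls and Lemma~\ref{two}. The loss in Lemma~\ref{chain} is at most
\[
\mu^C\big((dM)^{1/n}+\sqrt\lambda\big)\le M\mu^{C'-\gamma_4(1-1/n)},
\]
where $C'$ does not depend on $\gamma_4$. For $\gamma_4$ large this is $o(M)$. Hence $\norm u\le e^{CM}\norm u_{L^2(\omega)}$, and \eqref{quasi} follows.

For the damped equation, let $(L-s^2+is\chi)v=f$ with $s\in\R\setminus\{0\}$. Taking imaginary parts gives $|s|\norm{\sqrt\chi\,v}^2\le\norm f\norm v$. We insert this in \eqref{quasi} with $z=s^2$. The generator $\mathcal A$ of the damped equation has compact resolvent and is invertible. So it has no imaginary spectrum, and
\[
\norm{(is-\mathcal A)^{-1}}\le\exp\big(C(1+|s|)\log^\gamma(2+|s|)\big).
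\]
The Batty--Duyckaerts theorem, recalled in Section~\ref{app1}, gives the decay rate.\qed

\subsection{Unique continuation}
We prove Theorem~\ref{thU}. Suppose that $u\ne0$. By connectedness there is a rational ball $O'$, with double $O\Subset G$, such that $u$ vanishes on an open subset of $O'$ but not on all of $O'$. After multiplication by a constant, $u$ is a normalized solution in (U) for every $M$. Choose a cylinder $\mathcal Z\Subset O'$ with $u=0$ near one base and $|u|\ge c>0$ on the other.

Apply Lemma~\ref{scale} with $\tau=\mu$, $\eps=\eps_i=M^{-2}$ and $K=CM^n/\mu$ from \eqref{K}. Denote the resulting functions by $\varrho_i$ and $\Phi_i$. On $\mathcal Z$ the function $r_0$ is bounded below, independently of $i$. Set
\[
Y_i=\{x\in\mathcal Z:\Phi_i(x)<-0.6M\},\qquad E_i=\{x\in Y_i:\Phi_i(x)>-0.9M\}.
\]

\emph{Lower bound for $|E_i|$.} A segment parallel to the axis that meets $\{\varrho_i<4\eps\}$ has length at least $\eps$ in $\{\varrho_i<5\eps\}$. By (i), the proportion of such segments is at most $CK\eps^{n-1}\le CM^{2-n}$. On every other segment, $\Phi_i$ starts below $-0.9M$, by (ii), and ends above $\log c$. So the segment contains a piece, lying in $E_i$, across which $\Phi_i$ changes by $0.3M$. By (iii) and (i),
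\[
c\,\frac M\mu\le\int_{E_i}\frac{dx}{\varrho_i}\le C+CM\mu^{-1/n}|E_i|^{1-1/n}.
\]
Hence $|E_i|\ge c/\mu$, and $\sum_i|E_i|=\infty$.

\emph{Upper bound.} Let $x\in Y_{i+1}$ with $\varrho_{i+1}(x)\ge4\eps_i$. Then $|u|<e^{-1.2M}$ on $\overline B(x,\eps_i)$, where $M=2^i$. By (ii), $\Phi_i(x)\le-M+2i\mu<-0.9M$, so $x\in Y_i\setminus E_i$. By (i), the set where $\varrho_{i+1}<4\eps_i$ has measure at most $CM^{-n}$ in $\mathcal Z$. Thus
\[
|Y_{i+1}|\le|Y_i|-|E_i|+C2^{-ni}.
\]
This gives $\sum_i|E_i|<\infty$, a contradiction.\qed

\section{Appendix}

\subsection{A few classical facts}\label{app1}
The constants in the first three items depend only on $n$ and $\kappa$, and also on $\Omega$ in \eqref{weyl}.

\emph{Interior estimates} \cite[Ch.~8]{GT}. There is $\alpha_*>0$ such that
\begin{equation}\label{DG}
\sup_{B_{s/2}}|W|+s^{\alpha_*}[W]_{C^{\alpha_*}(B_{s/2})}\le Cs^{-n/2}\norm W_{L^2(B_s)}+Cs^2\sup_{B_s}|LW| .
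\end{equation}
Applied to $\ps We$ for all unit vectors $e$, this extends to $\H$-valued functions.

\emph{Green function} \cite{GW}. The Dirichlet Green function of $L$ in a ball $B$ lies between $0$ and $C|x-y|^{2-n}$. It is at least $c|x-y|^{2-n}$ when $|x-y|\le\frac12\dist(y,\partial B)$.

\emph{Spectral bounds.} The min-max principle and Nash's heat kernel bound give, for $\lambda\ge1$,
\begin{equation}\label{weyl}
\dim E_\lambda\le C\lambda^{n/2},\qquad\sup|u|\le C\lambda^{n/4}\norm u\quad(u\in E_\lambda).
\end{equation}
The same bound on the dimension holds on open subsets of $\Omega$. Moreover $\cos(t\sqrt L)$ propagates supports with speed at most $C$, see \cite{Si}.

\emph{The Lebeau--Robbiano theorem}, in the form of \cite{LMi}. If a nonnegative selfadjoint operator on $L^2(\Omega)$ satisfies \eqref{spec} with $0<a<1$, its heat equation is null controllable from $\omega$ in any time $T$, with cost at most $C\exp(CT^{-a/(1-a)})$.

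\emph{The Batty--Duyckaerts theorem} \cite{BD}. Let $\mathcal A$ generate a bounded semigroup and have no imaginary spectrum. Suppose that $\norm{(is-\mathcal A)^{-1}}\le m(|s|)$, with $m$ continuous and increasing. Then $\norm{e^{t\mathcal A}\mathcal A^{-1}}\le C/m_{\log}^{-1}(t/C)$ for large $t$, where $m_{\log}(s)=m(s)(\log(1+m(s))+\log(1+s))$.

\subsection{Proofs of some intermediate results}\label{app2}
We begin with two dimension bounds, both obtained by iterating the Caccioppoli and Poincar\'e inequalities. The first was proved for cubes by M.~Hauck, C.~Ma and D.~Peterseim \cite{HMP}. We include a proof for balls.

\begin{lem}\label{width}
In (U) there is a space $\mathcal N$ of dimension at most $CM^{n-1}$ such that $\dist_{H^1(O')}(v,\mathcal N)\le e^{-4M}\norm v_{H^1(O)}$ whenever $Lv=0$ in $O$.
\end{lem}

\begin{proof}
Interpolate between $O'$ and $O$ by concentric balls, in $10M$ equal steps $\delta$. On each ball consider the solutions modulo constants, with the norm $\norm{\nabla v}$. Restriction from $B_{s+\delta}$ to $B_s$ is a compact contraction.

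Cover the shell $B_{s+\delta/2}\setminus B_s$ by $k\le C_\eta M^{n-1}$ lattice cubes of side $\eta\delta$. If $v$ has the same mean on all of them, the two inequalities give $\norm{\nabla v}_{L^2(B_s)}\le C\eta\norm{\nabla v}_{L^2(B_{s+\delta})}$. Fix $\eta$ with $C\eta\le1/e$. The product of the first $2k$ singular values of each step is then at most $e^{-k}$. Such products are submultiplicative, being norms on an exterior power. So the $2k$-th singular value of the restriction from $O$ to $O'$ is at most $e^{-5M}$. We let $\mathcal N$ be spanned by the first $2k$ singular vectors and the constants.
\end{proof}

\begin{lem}\label{rank}
In (Q), for every open $Y\subset\Omega$ there is a subspace of $E_{R\lambda}$, of codimension at most $\mu^CN(Y)$, on which $\norm v_{L^2(Y)}\le e^{-\mu}\norm v$.
\end{lem}

\begin{proof}
Put $\ell=(R\lambda)^{-1/2}$ and $J=\lceil\mu\rceil$. Let $v_l=(\ell^2L)^lv$, extended by zero, so that $\norm{v_l}\le\norm v$. Let $Y_j$ be the $j\ell$-neighborhood of $Y$. We require that each $v_l$, $l\le J$, have mean zero on all lattice cubes of side $\eta\ell$ that meet $Y_{2J}$. For fixed $\eta$, these are at most $\mu^CN(Y)$ conditions. The two inequalities then give, for $l\le J$ and $j\le2J$,
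\[
\norm{v_l}_{L^2(Y_j)}\le C\eta\ell\norm{\nabla v_l}_{L^2(Y_{j+1})}\le C'\eta\max\big(\norm{v_l}_{L^2(Y_{j+2})},\norm{v_{l+1}}_{L^2(Y_{j+2})}\big).
\]
We choose $C'\eta\le1/e$ and iterate $J$ times.
\end{proof}

\subsubsection{Proof of Lemma~\ref{cluster}}
We use a Wegner-type argument \cite{We}. Put $\ell=\lambda^{-1/2}$ and $w=e^{-\theta\mu/2}$. For $t\in\ell\Z$, let $L_t^-$ and $L_t^+$ be the Dirichlet operators on $\Omega\cap\{x_1<t\}$ and $\Omega\cap\{x_1>t+\ell\}$.

Fix a bump size $2^{-j}\in[\ell/8,\ell/4)$. Add $s$ to the coefficients of all the $N\le M^C$ bumps of this size that meet the first set. This multiplies $L_t^-$ by $e^s$ and leaves $L_t^+$ unchanged. All eigenvalues are bounded below by a positive constant. So a given eigenvalue of $L_t^-$ lies within $w$ of a given eigenvalue of $L_t^+$ only for $s$ in an interval of length $Cw$. By Fubini's theorem along this direction, that event has probability at most $CwNj!/\sigma$.

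At most $M^C$ choices of $t$ and of eigenvalue indices are relevant below $2\lambda$, by \eqref{weyl}. By Borel--Cantelli, almost surely for large $M$, no $z\in[0,\lambda]$ is within $w/2$ of both spectra for the same $t$.

Now let $\mathcal N\ne0$ be the spectral subspace of $L$ for $[z-w^2,z+w^2]$. Take the largest $t\in\ell\Z$ such that $\dist(z,\operatorname{spec}L_t^-)>w/2$. It exists, since the domain of $L_t^-$ is empty for small $t$ and equals $\Omega$ for large $t$. By maximality and the preceding paragraph, $\dist(z,\operatorname{spec}L_{t+\ell}^+)>w/2$.

Let $Y=\Omega\cap\{t-2\ell<x_1<t+4\ell\}$, so that $N(Y)\le C\lambda^{(n-1)/2}$. Suppose that some unit vector $v\in\mathcal N$ lies in the subspace of Lemma~\ref{rank}. Let $\chi^-(x_1)$ pass from $1$ to $0$ on $[t-\ell,t]$, and let $\chi^+(x_1)$ pass from $0$ to $1$ on $[t+2\ell,t+3\ell]$. By Caccioppoli's inequality on $Y$, both $(L_t^--z)\chi^-v$ and $(L_{t+\ell}^+-z)\chi^+v$ have $H^{-1}$ norm at most $M^Cw^2$. Hence $\norm{\chi^\pm v}\le M^Cw$. Together with $\norm v_{L^2(Y)}\le e^{-\mu}$, this contradicts $\norm v=1$. So $\dim\mathcal N\le\mu^CN(Y)\le d$, if $\gamma_2$ is large.\qed

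\subsubsection{Proof of Lemma~\ref{linear}}
In (U), write $W=L^{-1}LW+v$. Then $Lv=0$ and $\norm v_X\le C\norm W_X$, so (a) follows from Lemma~\ref{width}. For (b), take $E=\mathcal N|_Y$ and $H=L^{-1}f$. The left side of \eqref{dual} equals $|\int fv|$, and Lemma~\ref{width} applies again.

In (S), $\L$ acts on the $j$-th eigenfunction as $\lambda_j-\Lambda S$. If $\lambda_j>\Lambda$, this operator is invertible. If $\lambda_j<\Lambda$, it has a one-dimensional kernel and, since $SS^*=1$, the right inverse $S^*(\lambda_jS^*-\Lambda)^{-1}$. In both cases the right inverse has norm at most $|\lambda_j-\Lambda|^{-1}$. So $\L$ has a right inverse $H^{-1}\to H^1_0$ of norm at most $M^C$, and (a) holds with $\mathcal N=\ker\L$. For (b), take $E=E_{R\Lambda}|_Y$ and $H=(L-\Lambda S^*)^{-1}f$, the inverse being taken on the modes above $R\Lambda$. The left side of \eqref{dual} vanishes, and \eqref{near} follows from
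\[
H-L^{-1}f=\Lambda S^*(L-\Lambda S^*)^{-1}L^{-1}f .
\]

In (Q), let $\mathcal N$ be spanned by the eigenfunctions with $|\lambda_j-z|\le e^{-\theta\mu}$. Then (a) follows from the spectral theorem. By Lemma~\ref{rank}, the restriction map $E_{R\lambda}\to L^2(Y)$ has at most $d_Y$ singular values above $e^{-\mu}$. Let $E$ be spanned by the corresponding singular vectors in $L^2(Y)$ and by $\mathcal N|_Y$. If $f\perp E$, then $f\perp\mathcal N$, and the projection of $f$ on $E_{R\lambda}$ has norm at most $e^{-\mu}\norm f$. Put $H=(L-z)^{-1}f$, the inverse being taken on $\mathcal N^\perp$. The left side of \eqref{dual} vanishes. In $H-L^{-1}f=z(L-z)^{-1}L^{-1}f$, the modes above $R\lambda$ contribute at most $CR^{-1}\norm f_{H^{-1}}$ to \eqref{near}. The other modes contribute at most $M^Ce^{(\theta-1)\mu}\norm f$.\qed

\end{document}
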